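\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Rc}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\del}{\partial}
\newcommand{\q}{\mathbf q}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\P}{\operatorname{\mathbf P}}
\DeclareMathOperator{\E}{\mathbf E}
\DeclareMathOperator{\Cov}{Cov}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
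\numberwithin{equation}{section}

\title{Distribution functions of the Airy$_\beta$ line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The largest eigenvalues of Dyson's Brownian motion converge to the Airy$_\beta$ line ensemble. Formulas for its distribution functions at two or more times have been available only in the determinantal case $\beta=2$. We give such formulas for every $\beta>0$. The joint law at two times is a convergent series whose terms are obtained from the one-time law by an explicit recursion. The law at any number of times is a vacuum expectation of operators built from the same input. In the real and quaternion cases, this expresses the largest eigenvalue process of the GOE and GSE diffusions in terms of Painlev\'e II. The recursion comes from the Bloemendal--Vir\'ag equation for spiked random matrices, with the number of spikes left arbitrary. As an application we obtain the complete large time expansions of the two-time distribution and of the covariance.
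\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The largest eigenvalue of a Gaussian random matrix fluctuates according to a \textbf{Tracy-Widom law}. Tracy and Widom (1994, 1996) computed these laws in terms of Painlev\'e II in the real, complex and quaternion cases $\beta=1,2,4$. For general $\beta>0$ they are described by the \textbf{stochastic Airy operator} $\mathcal H_\beta=-d^2/dx^2+x+\frac2{\sqrt\beta}b'_x$ on the half-line, proposed by Edelman and Sutton (2007) and established by Ram\'irez, Rider and Vir\'ag (2011) (\textbf{RRV}).

Bloemendal and Vir\'ag (2013) showed that a critical rank one perturbation, or \textbf{spike}, changes only the boundary condition of this operator, to $f'(0)=wf(0)$. This settled the rank one real case of the phase transition of Baik, Ben Arous and P\'ech\'e (2005). They also found that the distribution function of the top eigenvalue solves
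\begin{equation}\label{BV}
\frac{\del F}{\del x}+\frac2\beta\frac{\del^2F}{\del w^2}+(x-w^2)\frac{\del F}{\del w}=0,
\end{equation}
and asked what further structure is present at general $\beta$.

These results concern a single matrix. Dyson (1962) let the matrix move, and the largest eigenvalue then becomes a stochastic process. At $\beta=2$ its limit is the \textbf{Airy process} of Pr\"ahofer and Spohn (2002) and Johansson (2003), whose distribution functions are Fredholm determinants. They satisfy differential equations (Tracy and Widom 2004, Adler and van Moerbeke 2005), and their behaviour at large time separation is known in detail (Widom 2004, Shinault and Tracy 2011).

Much less is known for other $\beta$, even in the real case. The GOE diffusion is not known to be Pfaffian, and Bornemann, Ferrari and Pr\"ahofer (2008) showed numerically that the natural candidate from growth models, the Airy$_1$ process, is not its limit. Existence of a limit was proved by Sodin (2015) for $\beta=1,2$ and by Landon (2020) for $\beta\ge1$. For all $\beta>0$, the \textbf{Airy$_\beta$ line ensemble} was constructed by Gorin, Xu and Zhang (2024), who computed joint moments of the sums $\sum_ke^{s\A_k(t)}$ over its lines. Huang and Zhang (2024) characterized it through the evolution of its Stieltjes transform; see also Huang, Xu and Xu (2026) for its universality. To our knowledge, there has been no formula for the joint distribution function of the top line at two times for any finite $\beta\ne2$.

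We find such formulas here, for all $\beta$ and any number of times. The starting point is that \emph{spikes diagonalize the dynamics}. Shifting a Gaussian matrix by a deterministic one multiplies its density by the generating function of the Hermite polynomials, and these are the eigenfunctions of Dyson's Brownian motion. The spiked distribution functions of all ranks therefore encode the eigenfunction expansion of the event $\{\lambda_1\le x\}$. Equation \eqref{BV} turns into a recursion for the coefficients of this expansion, and the recursion determines them from the unspiked law alone.

In detail, fix $\beta>0$ and put $\alpha=2/\beta$. Let $\lambda_1(t)\ge\dots\ge\lambda_N(t)$ be the stationary solution of
\begin{equation}\label{DBM}
d\lambda_i=\sqrt{2\alpha/N}\,db_i+\Bigl(\frac2N\sum_{j\ne i}\frac1{\lambda_i-\lambda_j}-\lambda_i\Bigr)dt,
\end{equation}
which exists for all $\beta>0$ (C\'epa and L\'epingle 1997). At each time its density is proportional to
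\begin{equation}\label{gas}
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_ie^{-\beta N\lambda_i^2/4}.
\end{equation}
For $\beta=1,2,4$ the $\lambda_i$ are the eigenvalues of a GOE, GUE or GSE matrix with Ornstein-Uhlenbeck entries. Set
\[
\A^N_k(t)=N^{2/3}\bigl(\lambda_k(N^{-1/3}t)-2\bigr).
\]
The limit $(\A_k)_{k\ge1}$ of these processes is the Airy$_\beta$ line ensemble, with time normalized so that $\A_1$ is the standard Airy process at $\beta=2$. By RRV, $\A_k^N(0)$ converges in law to minus the $k$th Dirichlet eigenvalue of $\mathcal H_\beta$. We write $F_k$ for the limiting distribution function, so that $F_1$ is Tracy-Widom($\beta$).

Given a smooth function $F(x)$, define $\Gamma_n=\Gamma_n(x;p_1,\dots,p_n)$ by $\Gamma_0=F$ and
\begin{equation}\label{rec}
\begin{split}
\Gamma_{n+1}(p,\q)=-p\,\del_x\Gamma_n(\q)+\int_0^p(p-s)\Bigl[&\bigl(x+(1-\alpha)s\bigr)\Gamma_{n+1}(s,\q)\\
&-\alpha\int_0^s\Gamma_{n+2}(r,s-r,\q)\,dr-\sum_{i=1}^nq_i\,\Gamma_n(s+q_i,\q^i)\Bigr]ds,
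\end{split}
\end{equation}
where $\q=(q_1,\dots,q_n)$ and $\q^i$ omits $q_i$. Every term on the right raises the degree in the variables $p,\q$. Hence \eqref{rec} has a unique solution in formal power series, and each coefficient is a finite combination of the functions $x^aF^{(b)}(x)$. The first terms are
\begin{equation}\label{first}
\begin{aligned}
\Gamma_1&=-\Bigl(p+\frac{xp^3}6+\frac{(1-\alpha)p^4}{12}+\frac{x^2p^5}{120}\Bigr)F'-\frac{\alpha p^5}{120}F''+\cdots,\\
\Gamma_2&=pq\,F''+\frac{pq(p^2+q^2)}6\,(xF')'+\frac{p^2q^2}2F'+\cdots.
\end{aligned}
\end{equation}

Let $\F$ be the \textbf{Fock space} of sequences $f=(f_n)_{n\ge0}$ of symmetric functions on $\R_+^n$, with inner product
\[
\ip{f,g}=\sum_{n\ge0}\frac{\alpha^n}{n!}\int_{\R_+^n}f_n\,g_n\,\frac{dp_1\cdots dp_n}{p_1\cdots p_n}.
\]
The \textbf{vacuum} is $\Omega=(1,0,0,\dots)$. The \textbf{number operator} $\nu$ multiplies $f_n$ by $n$, and the \textbf{energy} $H$ multiplies it by $p_1+\dots+p_n$. Let $\Pi_E$ be the projection onto $\{H\le E\}$.

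\begin{theorem}\label{t.two}
Let $\beta>0$. Each $F_k$ extends to an entire function. The power series $\Gamma_n^k$ obtained from $F=F_k$ are symmetric. For $x\in\R$ and every $E$, the sum of the homogeneous parts of $\Gamma^k(x)=(\Gamma^k_n)_{n\ge0}$ converges absolutely in $\Pi_E\F$, and it defines an element of $\F$ of norm at most one. For all $k,k'\ge1$, $x,y\in\R$ and $t>0$,
\begin{equation}\label{two}
\P\bigl(\A_k(0)\le x,\ \A_{k'}(t)\le y\bigr)=\sum_{n\ge0}\frac{\alpha^n}{n!}\int_{\R_+^n}\Gamma^k_n(x;\mathbf p)\,\Gamma_n^{k'}(y;\mathbf p)\prod_{i=1}^n\frac{e^{-tp_i}\,dp_i}{p_i}.
\end{equation}
\end{theorem}

\begin{remark}
For $\beta=1,4$ the input $F_1$ is explicit. For example, at $\beta=1$ it equals $\exp\bigl(-\frac12\int_x^\infty(u(s)+(s-x)u(s)^2)\,ds\bigr)$, where $u$ is the Hastings-McLeod solution of Painlev\'e II. Thus \eqref{two} is a Painlev\'e II formula for the largest eigenvalue of the GOE and GSE diffusions at two times.
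\end{remark}

\begin{remark}
To see the connection with spikes, form $\sum_n\frac1{n!}\int\Gamma_n\prod_ie^{-wp_i}dp_i/p_i$ as a formal series in $1/w$. Differentiating \eqref{rec} twice in $p$ and taking a Laplace transform shows that this series solves \eqref{BV}. Its coefficients therefore obey the recursion noted by Rumanov (2016). Several spikes correspond to replacing $e^{-wp}$ by $\sum_je^{-w_jp}$. We use this observation only as motivation.
\end{remark}

Let $\Gamma^{k,d}$ be the part of $\Gamma^k$ of degree $d$, and put
\[
c_d(x,y)=\sum_{d'+d''=d}\ip{\Gamma^{k,d'}(x),\,e^{-H}\,\Gamma^{k',d''}(y)}.
\]
This is a finite bilinear expression in the derivatives of $F_k(x)$ and $F_{k'}(y)$, with coefficients in $\mathbb Q[\alpha,x,y]$.

\begin{corollary}\label{c.large}
The series $\sum_dc_d(x,y)E^d/d!$ is entire in $E$ and bounded on $\R_+$, and
\[
\P\bigl(\A_k(0)\le x,\ \A_{k'}(t)\le y\bigr)=\int_0^\infty te^{-tE}\sum_{d\ge0}c_d(x,y)\frac{E^d}{d!}\,dE.
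\]
In particular this probability has the complete asymptotic expansion $\sum_dc_dt^{-d}$ as $t\to\infty$. With $F=F_k(x)$ and $\tilde F=F_{k'}(y)$, the expansion begins
\[
F\tilde F+\frac{\alpha F'\tilde F'}{t^2}+\frac{\alpha(x+y)F'\tilde F'+\frac12\alpha^2F''\tilde F''}{t^4}+\frac{4\alpha(1-\alpha)F'\tilde F'}{t^5}+O(t^{-6}).
\]
The covariance of the top line also has a complete expansion. If $\mu_j$ is the $j$th moment of Tracy-Widom$(\beta)$, then
\begin{equation}\label{cov}
\Cov\bigl(\A_1(0),\A_1(t)\bigr)=\frac2\beta\left(\frac1{t^2}+\frac{2\mu_1}{t^4}+\frac{4(1-2/\beta)}{t^5}+\frac{2\mu_2+\frac{10}3\mu_1^2}{t^6}\right)+O(t^{-7}).
\end{equation}
\end{corollary}

\begin{remark}
At $\beta=2$ these terms agree with Widom (2004) and Shinault and Tracy (2011). The term of order $t^{-5}$ is present for every other $\beta$. Formally setting $\alpha=0$ in \eqref{rec} leaves the Airy equation for $\Gamma_1$, and leads to the covariance found by Gorin and Kleptsyn (2024) at $\beta=\infty$.
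\end{remark}

For more than two times we need operators. Write $(a(p)f)_n(\q)=f_{n+1}(p,\q)$. Let $\K=L^2(\R_+,dp;\F)$. On $\K$ the energy is $H+p$; we denote it again by $H$, and its spectral projections by $\Pi_E$. For $f\in\F$ and $Y\in\K$ define
\begin{gather*}
(Jf)(p)=a(p)f,\qquad(S_lY)(p)=Y(p-l)\mathbf 1_{p>l},\qquad(IY)(p)=\int_0^p(p-s)Y(s)\,ds,\\
(LY)(p)=(\alpha-1)pY(p)+\alpha\int_0^pa(s)Y(p-s)\,ds+\alpha\int_0^\infty a(s)^*Y(p+s)\,ds.
\end{gather*}
The last term is the adjoint of the one before it. Its $n$th component is $\sum_iq_iY_{n-1}(p+q_i;\q^i)$. Let $Gf=G_xf$ be the solution $Y$ of the Volterra equation
\begin{equation}\label{G}
Y=pf+I(x-L)Y,
\end{equation}
so that $Y''=(x-L)Y$ with $Y(0)=0$ and $Y'(0)=f$. For an operator $A$ on $\F$, put
\[
Q(A)=GA+\alpha\int_0^\infty S_l\,GAG^*S_l^*J\,dl.
\]
These expressions are understood on vectors of bounded energy. We call a family of operators $U(x)$ \textbf{entire} if, for each $E$, the function $\Pi_EU(x)\Pi_E2^{-\nu}$ extends to an entire function in operator norm.

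\begin{theorem}\label{t.multi}
Let $\beta>0$. For each $k\ge1$ there is a unique entire family of symmetric operators $U=U_k(x)$ on $\F$ with
\begin{equation}\label{comm}
JU=(1\otimes U)J-Q(\del_xU),\qquad\ip{\Omega,U\Omega}=F_k(x).
\end{equation}
It is given by the convergent series \eqref{series} in the derivatives of $F_k$, and it satisfies $0\le U_k(x)\le1$ for real $x$. For $t_1<\dots<t_m$,
\begin{equation}\label{multi}
\begin{split}
\lim_{N\to\infty}\P\bigl(&\A^N_{k_i}(t_i)\le x_i,\ i=1,\dots,m\bigr)\\
&=\bigl\langle\Omega,\,U_{k_1}(x_1)\,e^{-(t_2-t_1)H}\,U_{k_2}(x_2)\cdots e^{-(t_m-t_{m-1})H}\,U_{k_m}(x_m)\,\Omega\bigr\rangle.
\end{split}
\end{equation}
\end{theorem}

\begin{remark}
The lines $\A_k$ are continuous and the $F_k$ have no atoms, so the formula for the line ensemble extends by continuity to coinciding times. It therefore gives all finite-dimensional distributions. The only limit theorem used in the proof of \eqref{multi} is the one-time result of RRV.
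\end{remark}

In Section~\ref{s.2} we prove an exact form of \eqref{comm} for finite $N$ and deduce uniform bounds on the derivatives of the one-time law. Section~\ref{s.3} solves \eqref{comm} by an argument of Cauchy-Kovalevskaya type. Section~\ref{s.4} passes to the limit, and Section~\ref{s.5} treats two times.

Several ingredients come from earlier work. Dunkl operators were brought to the Airy$_\beta$ line ensemble by Gorin, Xu and Zhang (2024). The discrete version of $L$ is the Lax operator of Nazarov and Sklyanin (2013). The identities behind \eqref{rec} are Virasoro constraints with a boundary, as in Adler and van Moerbeke (2001). Their continuum form, in which a length is either split in two or joined to another, resembles the recursion of Mirzakhani (2007).

Some questions remain. We do not know whether \eqref{two} can be summed to a determinant or a Pfaffian at $\beta=1,4$. The formulas are best suited to large time separations, and we have not extracted the local Brownian behaviour from them.

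\section{An exact relation for finite $N$}\label{s.2}

Put $M=N^{1/3}$. In this section the $\lambda_i$ are unordered, with density \eqref{gas}. The symbols $H,\nu,J,L,I,G$ denote discrete versions of the operators above. Throughout the paper, constants $C$ depend only on $\beta$ unless otherwise indicated.

\subsection{The Hermite transform}

Let $s_{ij}$ exchange $\lambda_i$ and $\lambda_j$. Define the \textbf{Dunkl operators} and the \textbf{Hermite transform} of a polynomial $f$ by
\[
D_i=\frac\alpha N\del_i+\frac1N\sum_{j\ne i}\frac{1-s_{ij}}{\lambda_i-\lambda_j},\qquad\hat f=\exp\Bigl(-\frac N{2\alpha}\sum_iD_i^2\Bigr)f.
\]
We use the following standard properties (Dunkl 1989, 1991; Baker and Forrester 1997; R\"osler 1998).

\begin{fact}\label{f.dunkl}
\begin{enumerate}[(i)]
\item The $D_i$ commute, and the adjoint of $D_i$ with respect to \eqref{gas} is $\lambda_i-D_i$. If $u$ is symmetric, then $D_i(u\phi)=uD_i\phi+\frac\alpha N\phi\,\del_iu$.
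\item $D_i\hat f=\widehat{D_if}$ and $(\lambda_i-D_i)\hat f=\widehat{\lambda_if}$.
\item For the inner product $[f,g]=\E\hat f\hat g$, homogeneous polynomials of different degrees are orthogonal, and $[\lambda_if,g]=[f,D_ig]$.
\item If $f$ is symmetric and homogeneous of degree $d$, then $\hat f$ is an eigenfunction of the transition semigroup of \eqref{DBM}, with eigenvalue $e^{-dt}$. These functions span a dense subspace of the symmetric $L^2$ functions.
\end{enumerate}
\end{fact}

\subsection{The Lax operator}

Let $\Pc=\R[\pi_1,\pi_2,\dots]$, graded by $\deg\pi_m=m$. We evaluate its elements as symmetric polynomials by setting $\pi_m=\sum_i\lambda_i^m$. Put $a_m=m\,\del/\del\pi_m$. Give $\Pc$ the inner product in which $\Omega=1$ is a unit vector and $\pi_m^*=\alpha a_m$. Let $\nu$ count the factors of a monomial, and let $H=\deg/M$.

For $h=\sum_{l\ge0}z^lh_l\in\Pc[z]$, write $h^i$ for the polynomial obtained by setting $z=\lambda_i$. Put $\|h\|^2=M^{-1}\sum_l\|h_l\|^2$. We regard $h_l$ as the value of $h$ at the position $p=(l+1)/M$, so an element of total degree $d$ has energy $(d+1)/M$. Let $S$ be multiplication by $z$; its adjoint $S^*$ discards $h_0$ and divides by $z$.

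For $f\in\Pc$ put $Jf=\sum_mz^{m-1}a_mf$. Then $\del_if=(Jf)^i$ and $J$ preserves energy. Since $\sum_m\pi_ma_m=\deg$ and $\sum_m\pi_ma_m/m=\nu$, we have
\begin{equation}\label{JJ}
\alpha J^*J=H,\qquad\alpha J^*p^{-1}J=\nu.
\end{equation}
Finally, for $g\in\Pc$ define
\[
L(z^lg)=\frac1M\Bigl((\alpha-1)l\,z^lg+\alpha\sum_{s\ge1}z^{l+s}a_sg+\sum_{s=1}^lz^{l-s}\pi_sg\Bigr),\qquad B=1+\frac L{M^2}.
\]

\begin{lemma}\label{l.lax}
The operator $L$ is symmetric and preserves total degree. Each of its three terms has norm at most $Cd/M$ in degree $d$. For $h\in\Pc[z]$,
\begin{equation}\label{lax}
D_ih^i=(S^*Bh)^i,\qquad\frac1N\sum_ih^i=(Bh)_0.
\end{equation}
\end{lemma}

\begin{proof}
The third term is the adjoint of the second. For $h$ of degree $d$, Cauchy-Schwarz and \eqref{JJ} give
\[
\sum_l\Bigl\|\sum_{s=1}^la_sh_{l-s}\Bigr\|^2\le d\sum_{l,s}\|a_sh_l\|^2\le\frac{d^2}\alpha\sum_l\|h_l\|^2.
\]
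The first identity in \eqref{lax} follows from $\del_ig=(Jg)^i$ and, for $l\ge1$,
\[
\sum_{j\ne i}\frac{\lambda_i^l-\lambda_j^l}{\lambda_i-\lambda_j}=(N-l)\lambda_i^{l-1}+\sum_{s=1}^{l-1}\pi_s\lambda_i^{l-1-s}.
\]
For $h=z^lg$, both sides of the second identity equal $g$ if $l=0$, and $\pi_lg/N$ if $l\ge1$.
\end{proof}

The relevant degrees will be of order $M$. There the two inner products on $\Pc$ nearly agree.

\begin{lemma}\label{l.gram}
Define $\D$ by $[f,g]=\ip{f,\D g}$. In degree $d$ we have $\|\D-1\|\le e^{Cd^2/N}-1$.
\end{lemma}

\begin{proof}
Define $\D'$ on $\Pc[z]$ by $\frac1{MN}\sum_i[h^i,\tilde h^i]=\ip{h,\D'\tilde h}$, and use subscripts for degrees. Write $h=h_0+SS^*h$, and apply Fact~\ref{f.dunkl}(iii) and \eqref{lax}. This gives
\[
\D'_d=\bigl(\D_d\oplus S\D'_{d-1}S^*\bigr)B,
\]
where $\D_d$ acts on the coefficient of $z^0$. For $f,g\in\Pc$ of degree $d\ge1$, Euler's identity gives
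\[
d\,[f,g]=\sum_i[\lambda_i\del_if,g]=\sum_i[\del_if,D_ig]=\alpha M\ip{Jf,\D'_{d-1}Jg}.
\]
By \eqref{JJ}, it follows that $\|\D_d-1\|\le\|\D'_{d-1}-1\|$. Hence
\[
1+\|\D'_d-1\|\le\bigl(1+\|\D'_{d-1}-1\|\bigr)(1+Cd/N),
\]
and $\D_0=\D'_0=1$ starts the induction.
\end{proof}

\subsection{The commutation relation}

Fix $k$. Put $X=2+x/M^2$, and let $u$ be the indicator of the event that fewer than $k$ particles exceed $X$. Define $U=U_N(x)$ by
\[
\ip{f,Ug}=\E[u\,\hat f\,\hat g],\qquad f,g\in\Pc.
\]
Here $Ug$ is a formal sum of homogeneous parts. The matrix entries of $U$ are entire in $x$, as one sees by translating all the particles by $X$. The vacuum entry is $F_N(x)=\P(\A_k^N(0)\le x)$. Primes will denote derivatives in $x$.

Let $Gf$ be the formal solution $Y$ of
\begin{equation}\label{Gd}
M^2(Y_{l+1}-2Y_l+Y_{l-1})=(xY-LSY)_l\quad(l\ge0),\qquad Y_{-1}=0,\quad Y_0=f/M.
\end{equation}
Equivalently, $Y=pf+I(x-LS)Y$ with $(IY)_l=M^{-2}\sum_{l'<l}(l-l')Y_{l'}$. This determines $Y$ by induction on total degree.

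\begin{proposition}\label{p.exact}
Define $\tilde J$ by $(\tilde Jg)_{m-1}=\bigl(B(S^*B)^{m-1}Jg\bigr)_0$. Then
\begin{equation}\label{exact}
JU=(1\otimes U)\tilde J-GU'-\frac\alpha M\sum_{l\ge1}S^lGU'G^*(S^*B)^{l-1}J.
\end{equation}
The same identity holds for $\D$ in place of $U$, with $0$ in place of $U'$.
\end{proposition}

\begin{proof}
For arbitrary polynomials $f,g$ put
\[
U(f,g)=\E[u\hat f\hat g],\qquad V_i(f,g)=\frac\alpha N\E[\hat f\hat g\,\del_iu].
\]
The derivative $\del_iu$ is a measure on the hyperplane $\lambda_i=X$, and \eqref{gas} is continuous, so $V_i$ is well defined. Parts (i) and (ii) of Fact~\ref{f.dunkl}, applied to mollifications of $u$, give
\[
U(\lambda_if,g)=U(f,D_ig)+V_i(f,g).
\]
Take $f,g\in\Pc$, iterate this $m$ times and sum over $i$:
\begin{equation}\label{iter}
U(\pi_mf,g)=U\Bigl(f,\sum_iD_i^mg\Bigr)+\sum_{l=0}^{m-1}\sum_iV_i(\lambda_i^{m-1-l}f,D_i^lg).
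\end{equation}

We now express the last sum through $U'$. Because $(\lambda_i-X)\del_iu=0$, the form $V_i$ vanishes when either argument lies in the range of $\lambda_i+D_i-X$. By \eqref{lax}, this operator acts on $\Pc[z]$ as $S+S^*B-X$. Define $\Rc:\Pc[z]\to\Pc$ by induction on degree, through
\[
\Rc f=f\quad(f\in\Pc),\qquad\Rc Sh=\Rc(X-S^*B)h.
\]
Then $h-\Rc h$ lies in the range of $S+S^*B-X$. The adjoint satisfies $(S^*+BS-X)\Rc^*f=0$ and $(\Rc^*f)_0=Mf$. Comparing with \eqref{Gd} shows that $\Rc=M^2G^*$. Since $\sum_i\del_iu=-M^2\del_xu$, we obtain
\[
\sum_iV_i(h^i,\tilde h^i)=-\frac\alpha M\ip{\Rc h,U'\Rc\tilde h}.
\]
For $h=z^sf$, the right side equals $-\alpha\ip{f,(GU'\Rc\tilde h)_s}$.

By \eqref{lax}, for $l\ge1$ the polynomial $D_i^lg$ corresponds to $\tilde h=\frac\alpha N(S^*B)^{l-1}Jg$. Also $\sum_iD_i^mg=\alpha(\tilde Jg)_{m-1}$. The left side of \eqref{iter} is $\alpha\ip{f,(JUg)_{m-1}}$. Dividing \eqref{iter} by $\alpha$ therefore gives the coefficient of $z^{m-1}$ in \eqref{exact}. The last claim is the case $u=1$.
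\end{proof}

\subsection{Derivatives of the one-time law}

Let $v=v_N(x)=U\Omega$, and write $\|f\|_E=\|\Pi_Ef\|$. Since $\ip{v,f}=\E[u\hat f]$, Cauchy-Schwarz and Lemma~\ref{l.gram} give
\begin{equation}\label{vbound}
\|v\|_E\le e^{CE^2/M},\qquad\|v-F_N\Omega\|_E\le e^{CE^2/M}\sqrt{F_N(1-F_N)}.
\end{equation}
Combined with the exact relation, these bounds control derivatives of all orders.

\begin{lemma}\label{l.deriv}
\begin{enumerate}[(i)]
\item Given $R$, $C_0$ and a bounded set of real $x$, there is $C_1$ such that $|F_N^{(r)}(x)|\le C_1\,r!\,R^{-r}$ for all large $N$ and all $r\le C_0M$. Consequently $F_k$ is entire, and $F_N^{(r)}\to F_k^{(r)}$ locally uniformly on $\R$ for each $r$.
\item For each $r\ge1$ and all large $N$, we have $\|v^{(r)}(x)\|_1\le C_r(1+|x|)^r\sqrt{F_N(1-F_N)}$ for all real $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applied to $\Omega$, the relation \eqref{exact} reads $Jv=-Gv'$. Thus $Y=Jv$ satisfies the difference equation in \eqref{Gd}, with $Y_0=-v'/M$.

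Let $\delta$ be a positive multiple of $1/M$, and put $\eta_l=\bigl(1-\frac{l+1}{\delta M}\bigr)_+^2$ for $l\ge-1$. Multiply the equation by $\eta_l$ and sum by parts:
\[
v'=\frac1M\sum_{l\ge0}\Bigl(-M^2(\eta_{l+1}-2\eta_l+\eta_{l-1})Y_l+\eta_l(xY-LSY)_l\Bigr).
\]
Only positions $p\le\delta$ contribute, and the first coefficient is at most $2\delta^{-2}$ in absolute value. Thus $v'=(A_0+xA_1)v$, where $A_0,A_1$ do not depend on $x$ and annihilate $\Omega$. By Cauchy-Schwarz, \eqref{JJ} and Lemma~\ref{l.lax}, with $E'=E+\delta$,
\[
\|A_1f\|_E\le C\sqrt{\delta E'}\,\|f\|_{E'},\qquad\|A_0f\|_E\le C(\delta^{-2}+E')\sqrt{\delta E'}\,\|f\|_{E'}.
\]
Differentiating gives $v^{(s+1)}=(A_0+xA_1)v^{(s)}+sA_1v^{(s-1)}$. Part (ii) follows by taking $\delta\in[1,2]$ and using the second bound in \eqref{vbound}.

For (i), fix a large $\kappa$ and choose $\delta\in[\kappa/\sqrt r,\,2\kappa/\sqrt r]$. All the energies that occur are at most $r\delta\le2\kappa\sqrt r$. So the two norms above are at most $C\kappa$ and $C(r/\kappa+\kappa^2\sqrt r)$. The recursion for $\|v^{(s)}\|_{(r-s)\delta}$ then yields
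\[
|F_N^{(r)}(x)|\le\bigl(Cr/\kappa+C_\kappa(\sqrt r+|x|)\bigr)^r\,\|v\|_{2\kappa\sqrt r}.
\]
By \eqref{vbound}, the last factor is at most $e^{4C\kappa^2C_0}$. Taking $\kappa$ large compared with $R$ proves the bound. The consequences follow from the Arzel\`a-Ascoli theorem and the weak convergence $F_N\to F_k$.
\end{proof}

\section{Solving the limiting equation}\label{s.3}

We return to the continuum operators. The identities \eqref{JJ} hold for them as well, directly from the definition of $\F$. The argument of Lemma~\ref{l.lax}, with integrals in place of sums, shows that each term of $L$ preserves energy and has norm at most $CE$ on $\Pi_E\K$. When $x$ is complex, a star denotes the transpose, so that all expressions are holomorphic in $x$.

\subsection{Weighted bounds}

Fix $E>0$ and $\theta\ge1$, and put $\omega=e^{-\theta H}\Pi_E$. Call an operator $T$ \textbf{causal} if it does not lower the energy, that is, if $\Pi_{E'}T=\Pi_{E'}T\Pi_{E'}$ for all $E'$. For causal $T$ and arbitrary $A$, define
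\[
|T|=\max_{c\in\{1,1/2\}}\bigl\|c^\nu\omega\,T\,e^{\theta H}c^{-\nu}\Pi_E\bigr\|,\qquad\tn A=\|\omega A\,\omega\,2^{-\nu}\|.
\]
Then $|T_1T_2|\le|T_1||T_2|$ and $\tn{T_1AT_2^*}\le|T_1||T_2|\,\tn A$.

\begin{lemma}\label{l.G}
There is $C$ such that, whenever $\theta^2\ge C(E+|x|)$, the Neumann series for $G$ converges and
\[
|G|\le C\theta^{-3/2},\qquad|p^{-1/2}G|\le C\theta^{-1}.
\]
The same bounds hold for the sums of the norms of the individual terms of the series, with $x-L$ split into $x$ and $-L$.
\end{lemma}

\begin{proof}
Each term of $L$ changes $\nu$ by at most one, so $|L|\le CE$. After conjugation by $e^{-\theta p}$, the kernel of $I$ is $(p-s)e^{-\theta(p-s)}$. That of $p^{-1/2}I$ is at most $(p-s)^{1/2}e^{-\theta(p-s)}$. Young's inequality gives $|I|\le\theta^{-2}$ and $|p^{-1/2}I|\le C\theta^{-3/2}$.

The maps $f\mapsto pf$ and $f\mapsto p^{1/2}f$ from $\F$ to $\K$ have norms at most $C\theta^{-3/2}$ and $C\theta^{-1}$. Now use
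\[
G=\sum_{r\ge0}\bigl(I(x-L)\bigr)^rp,\qquad p^{-1/2}G=p^{1/2}+p^{-1/2}I(x-L)G.\qedhere
\]
\end{proof}

\subsection{The series}

Suppose that a symmetric $U$ satisfies \eqref{comm}. Multiply the relation on the left by $\alpha J^*p^{-1}$, use \eqref{JJ}, and add the transpose:
\[
\nu U+U\nu=2\alpha J^*p^{-1}(1\otimes U)J-\alpha J^*p^{-1}Q(U')-\alpha\,Q(U')^*p^{-1}J.
\]
The map $\Mc(A)=\int_0^\infty e^{-s\nu}Ae^{-s\nu}ds$ inverts the left side, except for the vacuum entry. Define
\[
\Theta(A)=2\alpha\,\Mc\bigl(J^*p^{-1}(1\otimes A)J\bigr),\qquad\Sigma(A)=-\alpha\,\Mc\bigl(J^*p^{-1}Q(A)+Q(A^*)^*p^{-1}J\bigr).
\]
If $P_0$ is the projection onto $\Omega$ and $F=\ip{\Omega,U\Omega}$, we obtain
\begin{equation}\label{fixed}
U=FP_0+\Theta(U)+\Sigma(U').
\end{equation}

\begin{lemma}\label{l.K}
Under the hypothesis of Lemma~\ref{l.G}, we have $\tn{\Theta(A)}\le\frac12\tn A$ and $\tn{\Sigma(A)}\le C_E\,\theta^{-1}\tn A$.
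\end{lemma}

\begin{proof}
By \eqref{JJ} we can write $\sqrt{\alpha/p}\,J=W\nu^{1/2}$ with $W$ a partial isometry. It preserves energy and lowers $\nu$ by one. The map $\Mc$ commutes with multiplication by functions of $H$ and $\nu$, and
\[
\|\Mc(\nu^{1/2}A\nu^{1/2})\|\le\tfrac12\|A\|,\qquad\|\Mc(\nu^{1/2}A)\|+\|\Mc(A\nu^{1/2})\|\le C\|A\|.
\]
The first bound follows from $\int_0^\infty\|\nu^{1/2}e^{-s\nu}f\|^2ds\le\frac12\|f\|^2$ and Cauchy-Schwarz. The second follows from the integrability in $s$ of $\sup_{n\ge1}\sqrt n\,e^{-sn}$.

We have $\tn{1\otimes A}\le\tn A$, and moving $2^{-\nu}$ through $W$ gains a factor $\frac12$. This proves the claim about $\Theta$.

For $\Sigma$, it remains to bound $\tn{p^{-1/2}Q(A)}$ and $\tn{Q(A^*)^*p^{-1/2}}$. Use Lemma~\ref{l.G} together with
\[
|J^*|\le C\sqrt E,\qquad|S_l|\le e^{-\theta l},\qquad|p^{-1/2}S_lG|\le e^{-\theta l}\,|p^{-1/2}G|.
\]
Both quantities are then at most $C(1+\sqrt E)\,\theta^{-1}\tn A$.
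\end{proof}

Put $K=K_x=(1-\Theta)^{-1}\Sigma$. The identity operator satisfies the relation in \eqref{comm}, so $(1-\Theta)^{-1}P_0=1$. Hence \eqref{fixed} becomes $U=F\cdot1+KU'$, and iteration suggests the formula
\begin{equation}\label{series}
U(x)=\sum_{r\ge0}(K_x\del_x)^r\bigl(F(x)\cdot1\bigr).
\end{equation}

\begin{proposition}\label{p.series}
If $F$ is entire, then \eqref{series} converges in each of the norms $\|\Pi_E\,\cdot\,\Pi_E2^{-\nu}\|$, locally uniformly in $x\in\mathbb C$. Any entire symmetric solution of \eqref{comm} with vacuum entry $F$ equals its sum.
\end{proposition}

\begin{proof}
Let $A(\cdot)$ be holomorphic on the disc of radius $R$ about $x$. Take $\theta=r/E$, which is admissible on the whole disc once $r\ge r_0(E,|x|+R)$. By Lemma~\ref{l.K}, each factor $K$ costs at most $2C_E/\theta$. By Cauchy's estimate on $r$ nested discs, each derivative costs $r/R$. Removing the weights $e^{-\theta H}$ costs $e^{2\theta E}=e^{2r}$. Thus
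\begin{equation}\label{CK}
\bigl\|\Pi_E\,(K\del_x)^rA(x)\,\Pi_E2^{-\nu}\bigr\|\le(C_E'/R)^r\sup_{|y-x|\le R}\|\Pi_EA(y)\Pi_E2^{-\nu}\|,
\end{equation}
where $C_E'$ does not depend on $R$. Choose $R=2C_E'$. Taking $A=F\cdot1$ proves convergence. Taking $A=U$ shows that the remainder after $r$ iterations of $U=F\cdot1+KU'$ tends to zero.
\end{proof}

\section{Convergence}\label{s.4}

\subsection{Embedding}

For $p>0$ let $m(p)=\lceil Mp\rceil$. Identify $f\in\Pc$ with the element of $\F$ given by
\[
f_n(p_1,\dots,p_n)=\ip{\Omega,a_{m(p_1)}\cdots a_{m(p_n)}f}\prod_{i=1}^n\sqrt{\frac{Mp_i}{m(p_i)}}.
\]
Identify $h\in\Pc[z]$ with the step function $p\mapsto h_{m(p)-1}$ in $\K$. Both maps are isometries and commute with $\nu$. We extend the operators of Section~\ref{s.2} by zero on the orthogonal complements, and use a subscript $N$ where confusion is possible.

\begin{lemma}\label{l.blocks}
Fix $E>0$. After compression to energy at most $E$, the finite $N$ versions of
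\[
1,\quad e^{-tH},\quad J,\quad W,\quad I,\quad p^{-1/2}I,\quad f\mapsto pf,\quad f\mapsto p^{1/2}f,
\]
and of the three terms of $L$, converge strongly to their continuum counterparts, and so do their adjoints. Likewise $S\to1$ and $S^{\lceil lM\rceil}\to S_l$.
\end{lemma}

\begin{proof}
All these operators are bounded uniformly in $N$, so it suffices to test them on a dense set. Take vectors with finitely many nonzero components, each continuous and compactly supported in the open orthant. Every sum in the definitions is then a Riemann sum for the corresponding integral. We therefore have pointwise convergence off a null set, which includes $\{H=E\}$. The resulting components are bounded by a constant times $\prod_iq_i^{1/2}$ and are supported in a bounded set, so dominated convergence applies.
\end{proof}

\subsection{The operators}

\begin{proposition}\label{p.conv}
Let $U(x)$ be the sum \eqref{series} with $F=F_k$. For each real $x$ and each $E>0$, the compression of $U_N(x)$ to energy at most $E$ converges strongly to $\Pi_EU(x)\Pi_E$. Moreover $0\le U(x)\le1$, and $U$ satisfies \eqref{comm}.
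\end{proposition}

\begin{proof}
We work at energy at most $E$ throughout. The plan is to repeat Section~\ref{s.3} for the exact relation \eqref{exact}, uniformly in $N$, and then take limits term by term.

The relation \eqref{exact} differs in form from \eqref{comm} only through the factors $B=1+O(M^{-2})$. These preserve energy, and at most $EM+1$ of them occur in any product. They change the last term of \eqref{exact} by a relative error $O(M^{-1})$.

They also change $J$ into $\tilde J$. The coefficients of $Jg$ satisfy $\sum_l\|(Jg)_l\|^2\le CEM\|g\|^2$, so
\[
\|(\tilde Jg-Jg)_{m-1}\|\le C_E\,\frac m{M^2}\sqrt M\,\|g\|.
\]
The same holds after conjugation by $2^{\pm\nu}$. Since $\tilde J$ preserves energy, both $p^{-1/2}(\tilde J-J)$ and its adjoint have norm $|\cdot|$ at most $C_EM^{-1/2}$, uniformly in $\theta$.

Lemmas~\ref{l.G} and~\ref{l.K} hold for the discrete operators with the same proofs, since the sums $M^{-1}\sum_pp^be^{-\theta p}$ with $b\ge0$ are at most $C_b\theta^{-b-1}$. Include the terms containing $\tilde J-J$ in $\Theta_N$. Then
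\[
U_N=F_NP_0+\Theta_N(U_N)+\Sigma_N(U_N'),
\]
where $\Theta_N$ has norm at most $\frac23$ for large $N$, and $\Sigma_N$ has norm at most $C_E/\theta$. The last claim of Proposition~\ref{p.exact} gives $(1-\Theta_N)^{-1}P_0=\D$. Hence $U_N=F_N\D+K_NU_N'$, and $K_N$ satisfies \eqref{CK} uniformly in large $N$.

Now $G_N$ raises the energy by at least $1/M$. So an entry of $K_N(A)$ between degrees $d,d'$ involves only entries of $A$ between degrees whose sum is less than $d+d'$. The iteration therefore terminates, and
\begin{equation}\label{seriesN}
U_N(x)=\sum_{r\le2EM}(K_N\del_x)^r\bigl(F_N(x)\D\bigr).
\end{equation}
This expression and its first derivative involve derivatives of $F_N$ at $x$ only up to order $2EM+1$. We may thus replace $F_N$ by its Taylor polynomial of that order at $x$. By Lemma~\ref{l.deriv}(i), this polynomial is bounded on any fixed disc, uniformly in $N$. Also $\|\D-1\|=O(M^{-1})$ by Lemma~\ref{l.gram}. Then \eqref{CK} bounds the $r$th term of \eqref{seriesN}, multiplied on the right by $2^{-\nu}$, by a constant times $2^{-r}$ for all $r\ge r_0$, uniformly in $N$.

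Next fix $r$, and take $\theta$ large and fixed. The map $K_N$ is built from the operators of Lemma~\ref{l.blocks} and from functions of $\nu$. The operations used are products, uniformly convergent series, and integrals or Riemann sums with integrable majorants. All of these preserve strong convergence of uniformly bounded sequences, and the terms due to $B\ne1$ tend to zero in norm. Derivatives of $K_N$ in $x$ converge in the same sense, by Cauchy's formula. Finally $F_N^{(s)}(x)\to F_k^{(s)}(x)$ for $s\le r$. So the $r$th term of \eqref{seriesN} converges to that of \eqref{series}.

It follows that $U_N2^{-\nu}\to U2^{-\nu}$ strongly, and in the same way $U_N'2^{-\nu}\to U'2^{-\nu}$. Since $0\le U_N\le\D$ and the range of $2^{-\nu}$ is dense, we get $U_N\to U$ strongly and $0\le U\le1$. Passing to the limit in \eqref{exact} gives \eqref{comm}.
\end{proof}

\subsection{The distribution functions}

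\begin{proof}[Proof of Theorem~\ref{t.multi}]
Lemma~\ref{l.deriv} and Propositions~\ref{p.series} and~\ref{p.conv} give existence and uniqueness of $U_k$, and the series for it.

Let $u_i$ be the indicator of $\{\A^N_{k_i}\le x_i\}$, let $\tau_i=t_{i+1}-t_i$, and let $T_t$ be the semigroup of \eqref{DBM} at time $t/M$. By the Markov property, the probability in \eqref{multi} equals
\[
\E\bigl[u_1T_{\tau_1}\bigl(u_2\cdots T_{\tau_{m-1}}u_m\bigr)\bigr].
\]
After each $T_{\tau_i}$, insert the orthogonal projection onto the symmetric polynomials of degree at most $EM$. By Fact~\ref{f.dunkl}(iv), and because all the factors are contractions of $L^2$, the error is at most $\sum_ie^{-E\tau_i}$.

The projection of $u\hat g$ is the Hermite transform of $\D^{-1}\Pi_EU_Ng$. The truncated expression is therefore
\[
\bigl\langle\Omega,\,U_{N,k_1}(x_1)\,e^{-\tau_1H}\D^{-1}\Pi_E\,U_{N,k_2}(x_2)\cdots e^{-\tau_{m-1}H}\D^{-1}\Pi_E\,U_{N,k_m}(x_m)\,\Omega\bigr\rangle.
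\]
By Lemmas~\ref{l.gram} and~\ref{l.blocks} and Proposition~\ref{p.conv}, it converges to the right side of \eqref{multi} with $\Pi_E$ inserted at each step. Letting $E\to\infty$ completes the proof.
\end{proof}

\section{Two times}\label{s.5}

\begin{proof}[Proof of Theorem~\ref{t.two}]
Put $v(x)=U_k(x)\Omega$, so that $\|v\|\le1$ for real $x$. In view of Theorem~\ref{t.multi}, we only have to identify $v$ with $\Gamma^k$. Since $J\Omega=0$, the relation \eqref{comm} gives $Jv=-Gv'$. By \eqref{G}, this says
\begin{equation}\label{vec}
Jv=-p\,v'+I(x-L)Jv,
\end{equation}
which in components is \eqref{rec}.

Let $\sigma=\alpha\nu^{-1}J^*p^{-1}$. This is the map from $\K$ to $\F$ that symmetrizes a function of $(p,\q)$ in all its variables. We have $v=F_k\Omega-\sigma Gv'$, and $|\sigma G|\le C/\theta$ by Lemma~\ref{l.G}. The argument for \eqref{CK} then shows that
\[
v=\sum_{r\ge0}(-\sigma G\del_x)^rF_k\Omega
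\]
in each space $\Pi_E\F$. Expand every $G$ in its Neumann series. By the last statement of Lemma~\ref{l.G}, the resulting multiple series converges absolutely.

The operators $\sigma$, $p$, $Ix$ and $IL$ take homogeneous polynomials to homogeneous polynomials, and raise the degree by $0$, $1$, $2$ and $3$ respectively. Collecting terms, we get $v=\sum_dv^{(d)}$, where now $v^{(d)}$ denotes a finite sequence of symmetric polynomials, homogeneous of degree $d$. Here $\sum_d\|\Pi_Ev^{(d)}\|<\infty$ for every $E$, locally uniformly in $x\in\mathbb C$.

By scaling, $\|\Pi_Ev^{(d)}\|=E^d\|\Pi_1v^{(d)}\|$. Letting $E\to0$ shows that such homogeneous expansions are unique, and the same is true in $\K$. So \eqref{vec} holds degree by degree, and $v^{(d)}=\Gamma^{k,d}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.large}]
Put $\rho(E)=\ip{\Gamma^k(x),\Pi_E\Gamma^{k'}(y)}$, so that $|\rho|\le1$. The right side of \eqref{two} equals $\int_0^\infty te^{-tE}\rho(E)\,dE$. By scaling,
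\[
\ip{\Gamma^{k,d'},\Pi_E\Gamma^{k',d''}}=\frac{E^{d'+d''}}{(d'+d'')!}\,\ip{\Gamma^{k,d'},e^{-H}\Gamma^{k',d''}}.
\]
The sum over $d',d''$ converges absolutely for every $E$, by Theorem~\ref{t.two}. This proves the integral formula. Watson's lemma gives the asymptotic expansion, and its first terms are read off from \eqref{first}.

For the covariance take $k=k'=1$, and write $F=F_1$ and $v=\Gamma^1$. The limits of \eqref{vbound} and of Lemma~\ref{l.deriv}(ii) give
\[
\|v-F\Omega\|\le\sqrt{F(1-F)},\qquad\|\Pi_1\del_x^rv\|\le C_r(1+|x|)^r\sqrt{F(1-F)}\quad(r\ge1).
\]
By the tail estimates of RRV, $F(1-F)$ decays at least exponentially in $|x|$. Thus $\zeta=\int_\R(v-F\Omega)\,dx$ exists in $\F$. Hoeffding's covariance identity and \eqref{two} give
\[
\Cov\bigl(\A_1(0),\A_1(t)\bigr)=\ip{\zeta,e^{-tH}\zeta}=\int_0^\infty te^{-tE}\|\Pi_E\zeta\|^2\,dE.
\]

Write \eqref{vec} as $v=F\Omega+\T v$, where $\T f=\sigma\bigl(-pf'+I(x-L)Jf\bigr)$. For $E\le1$, the bounds in the proof of Lemma~\ref{l.G}, with $\theta=1/E$, give
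\[
\|\Pi_E\T f\|\le CE\bigl(\|\Pi_Ef'\|+(1+|x|)\,\|\Pi_E(f-f_0\Omega)\|\bigr).
\]
Hence the remainder $\T^Rv=v-\sum_{r<R}\T^r(F\Omega)$ satisfies $\int_\R\|\Pi_E\T^Rv\|\,dx=O(E^R)$. The terms with $1\le r<R$ are polynomials in $\mathbf p$ whose coefficients are integrable in $x$. So $\zeta$ has an expansion to all orders at small energy, obtained by integrating that of $\Gamma^1-F\Omega$ term by term. Watson's lemma then gives a complete expansion of the covariance.

By \eqref{first},
\[
\zeta_1(p)=-\Bigl(p+\frac{\mu_1p^3}6+\frac{(1-\alpha)p^4}{12}+\frac{\mu_2p^5}{120}+\cdots\Bigr).
\]
The components $\zeta_n$ with $n\ge2$ have no terms of degree less than four, because $\int F''=\int F'''=0$. They therefore contribute $O(t^{-8})$. Evaluating $\alpha\int_0^\infty\zeta_1(p)^2e^{-tp}\,dp/p$ term by term gives \eqref{cov}.
\end{proof}

\section*{References}
\addcontentsline{toc}{section}{References}
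\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Adler, M. and van Moerbeke, P. (2001). Hermitian, symmetric and symplectic random ensembles: PDEs for the distribution of the spectrum, \emph{Ann. of Math.} \textbf{153}: 149--189.
\item Adler, M. and van Moerbeke, P. (2005). PDEs for the joint distributions of the Dyson, Airy and Sine processes, \emph{Ann. Probab.} \textbf{33}: 1326--1361.
\item Baik, J., Ben Arous, G. and P\'ech\'e, S. (2005). Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices, \emph{Ann. Probab.} \textbf{33}: 1643--1697.
\item Baker, T. H. and Forrester, P. J. (1997). The Calogero-Sutherland model and generalized classical polynomials, \emph{Comm. Math. Phys.} \textbf{188}: 175--216.
\item Bloemendal, A. and Vir\'ag, B. (2013). Limits of spiked random matrices I, \emph{Probab. Theory Related Fields} \textbf{156}: 795--825.
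\item Bornemann, F., Ferrari, P. L. and Pr\"ahofer, M. (2008). The Airy$_1$ process is not the limit of the largest eigenvalue in GOE matrix diffusion, \emph{J. Stat. Phys.} \textbf{133}: 405--415.
\item C\'epa, E. and L\'epingle, D. (1997). Diffusing particles with electrostatic repulsion, \emph{Probab. Theory Related Fields} \textbf{107}: 429--449.
\item Dunkl, C. F. (1989). Differential-difference operators associated to reflection groups, \emph{Trans. Amer. Math. Soc.} \textbf{311}: 167--183.
\item Dunkl, C. F. (1991). Integral kernels with reflection group invariance, \emph{Canad. J. Math.} \textbf{43}: 1213--1227.
\item Dyson, F. J. (1962). A Brownian-motion model for the eigenvalues of a random matrix, \emph{J. Math. Phys.} \textbf{3}: 1191--1198.
\item Edelman, A. and Sutton, B. D. (2007). From random matrices to stochastic operators, \emph{J. Stat. Phys.} \textbf{127}: 1121--1165.
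\item Gorin, V. and Kleptsyn, V. (2024). Universal objects of the infinite beta random matrix theory, \emph{J. Eur. Math. Soc.} \textbf{26}.
\item Gorin, V., Xu, J. and Zhang, L. (2024). Airy$_\beta$ line ensemble and its Laplace transform, arXiv:2411.10829.
\item Huang, J., Xu, S. and Xu, Y. (2026). Dynamical edge universality and the Airy$_\beta$ line ensemble, arXiv:2611.25364.
\item Huang, J. and Zhang, L. (2024). A convergence framework for Airy$_\beta$ line ensemble via pole evolution, arXiv:2411.10586.
\item Johansson, K. (2003). Discrete polynuclear growth and determinantal processes, \emph{Comm. Math. Phys.} \textbf{242}: 277--329.
\item Landon, B. (2020). Edge scaling limit of Dyson Brownian motion at equilibrium for general $\beta\ge1$, arXiv:2009.11176.
\item Mirzakhani, M. (2007). Simple geodesics and Weil-Petersson volumes of moduli spaces of bordered Riemann surfaces, \emph{Invent. Math.} \textbf{167}: 179--222.
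\item Nazarov, M. and Sklyanin, E. (2013). Integrable hierarchy of the quantum Benjamin-Ono equation, \emph{SIGMA} \textbf{9}: 078.
\item Pr\"ahofer, M. and Spohn, H. (2002). Scale invariance of the PNG droplet and the Airy process, \emph{J. Stat. Phys.} \textbf{108}: 1071--1106.
\item Ram\'irez, J. A., Rider, B. and Vir\'ag, B. (2011). Beta ensembles, stochastic Airy spectrum, and a diffusion, \emph{J. Amer. Math. Soc.} \textbf{24}: 919--944.
\item R\"osler, M. (1998). Generalized Hermite polynomials and the heat equation for Dunkl operators, \emph{Comm. Math. Phys.} \textbf{192}: 519--542.
\item Rumanov, I. (2016). Painlev\'e representation of Tracy-Widom$_\beta$ distribution for $\beta=6$, \emph{Comm. Math. Phys.} \textbf{342}: 843--868.
\item Shinault, G. and Tracy, C. A. (2011). Asymptotics for the covariance of the Airy$_2$ process, \emph{J. Stat. Phys.} \textbf{143}: 60--71.
\item Sodin, S. (2015). A limit theorem at the spectral edge for corners of time-dependent Wigner matrices, \emph{Int. Math. Res. Not.} \textbf{2015}: 7575--7607.
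\item Tracy, C. A. and Widom, H. (1994). Level-spacing distributions and the Airy kernel, \emph{Comm. Math. Phys.} \textbf{159}: 151--174.
\item Tracy, C. A. and Widom, H. (1996). On orthogonal and symplectic matrix ensembles, \emph{Comm. Math. Phys.} \textbf{177}: 727--754.
\item Tracy, C. A. and Widom, H. (2004). Differential equations for Dyson processes, \emph{Comm. Math. Phys.} \textbf{252}: 7--41.
\item Widom, H. (2004). On asymptotics for the Airy process, \emph{J. Stat. Phys.} \textbf{115}: 1129--1134.
\end{list}

\end{document}
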